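\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defn}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\A}{{\mathbf{A}}}
\newcommand{\XX}{{\mathfrak{X}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cW}{{\mathcal{W}}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}
\title[The harmonic hull and Huygens' principle]
{The harmonic hull and Huygens' principle in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We find all operators of Laplace type on a real-analytic Riemannian
four-manifold whose solutions have harmonic hulls or, equivalently, whose
fundamental solution has no logarithmic term. They are the operators with a
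Penrose--Ward transform, together with two exceptions. A Lorentzian form of one
exception is a real wave equation that satisfies Huygens' principle and is
equivalent neither to the ordinary wave equation nor to that of a plane wave.
\end{abstract}
\maketitle

\section*{Introduction}
Let $(M,g)$ be a connected real-analytic Riemannian manifold of dimension four.
Let $P$ be a scalar differential operator with the same principal part as the
Laplacian and with arbitrary complex-valued real-analytic lower order
coefficients. We may write
\[P=\Delta_A+C,\]
where $\Delta_A$ is the Laplacian of a connection $d+A$ and $C$ is a function.
When $C=-\Scal/6$ we call $P$ a {\it coupled conformal Laplacian\/}. Write
$F=dA$, write $W$ for the Weyl tensor, and let $F^\pm$ and $W^\pm$ be their
self-dual and anti-self-dual parts. Two operators are {\it equivalent\/} if they
differ by a change of coordinates and by composition, on either side, with
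multiplication by non-vanishing functions.

In Euclidean space of even dimension at least four, the harmonic functions on a
domain all extend holomorphically to a common open set, the harmonic hull, whose
boundary is made of isotropic cones~\cite{ACL,EX}. Eastwood and Xu~\cite{EX}
deduce this from the Penrose transform and propose that transform as the natural
method in other settings. To formulate the curved problem, fix a small closed
ball $M_0\subset M$ and a small complex neighbourhood $\C M_0$ of it. Let
$\Gamma$ be the holomorphic extension of the squared distance.

\begin{defn}
For a connected open subset $\Omega$ of the interior of $M_0$, let
$\tilde\Omega$ be the component containing $\Omega$ of
\[\{z\in\C M_0:\Gamma(z,x)\neq0\mbox{ for all }x\in M_0\setminus\Omega\}.\]
We say that $P$ has harmonic hulls if, for all sufficiently small $M_0$ and
$\C M_0$ and all $\Omega$, every solution of $Pu=0$ on $\Omega$ extends
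holomorphically to~$\tilde\Omega$.
\end{defn}

\begin{defn}
Let $\Sigma(K)$ be the simply connected surface of constant curvature~$K$. The
exceptional operators are the coupled conformal Laplacians on
\[\Sigma(\epsilon)\times\Sigma(-\epsilon/4),\qquad\epsilon=\pm1,\]
for which $F$ is $i/4$ times the area form of the first factor.
\end{defn}

Our main result is the following.

\begin{theo}\label{main}
The following are equivalent.
\begin{enumerate}
\item $P$ has harmonic hulls.
\item The fundamental solution of $P$ has no logarithmic term.
\item $P$ is a coupled conformal Laplacian and either
\begin{enumerate}
\item locally, $W^+=0$ and $F^+=0$ for some orientation, or
\item $W\not\equiv0$ and, near each point where $W\neq0$, the operator $P$ is
equivalent to an exceptional operator.
\end{enumerate}
\end{enumerate}
\end{theo}

Condition (a) says that $M$ has a twistor space and that the connection comes
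from a holomorphic line bundle on it~\cite{ward}. Case (b) requires $F$ to be
imaginary. Thus, for operators with real coefficients, harmonic hulls exist
exactly when the Penrose--Ward transform does. For half conformally flat metrics
the twistor construction of the fundamental solution is due to
Atiyah~\cite{atiyah}. What is new is the converse, along with case~(b).

In Lorentzian signature, condition (2) is Huygens' principle, and finding the
operators that satisfy it is Hadamard's problem~\cite{hadamard}. Theorem
\ref{main} solves the elliptic form of this problem in dimension four. In the
hyperbolic form, the real examples known in dimension four are the ordinary wave
equation and G\"unther's wave equations on plane waves~\cite{g65}. The
conjecture that there are no others goes back to Carminati and
McLenaghan~\cite{CM} for the conformally invariant equation. For general scalar
equations it has been proved in Petrov types N and III~\cite{MW,CMS}; see
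\cite{BSW,gunther} for surveys. In this general form it is false.

\begin{theo}\label{wave}
The equation
\begin{equation}\label{new}
u_{tt}+\frac{1}{2r}\,u_t=u_{rr}+\frac{1}{4r^2}\Big(\Delta_{S^2}+\frac34\Big)u
\qquad\mbox{on }{\mathbf{R}}\times(0,\infty)\times S^2
\end{equation}
satisfies Huygens' principle. Its metric is of Petrov type D, so it is nowhere
equivalent to an equation on Minkowski space or on a plane wave.
\end{theo}

The possibility of such an example was foreseen by McLenaghan. In unpublished
work, checked in Chu's thesis~\cite{chu}, he found that the low order necessary
conditions do not exclude symmetric spaces of type~D. To our knowledge the
Huygens property itself had not been established. We do not classify the
hyperbolic equations here.

Earlier work on Hadamard's problem expands the logarithmic term about the
diagonal. We use the space of null geodesics instead. The absence of a logarithm
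forbids light cones to have fold caustics. A germ of a metric has no caustics,
but they appear when each null geodesic is replaced by its Zariski closure in a
Lagrangian Grassmannian. Without folds, each light cone must refocus along
circles of null directions, and these circles can be classified by projective
geometry. Sections \ref{log}--\ref{half} treat the operators in the list.
Sections \ref{generalities}--\ref{remaining} show that there are no others, and
Section~\ref{lorentz} proves Theorem~\ref{wave}.

\section{Harmonic hull and the logarithmic term}\label{log}
Hadamard's fundamental solution has the form $G=U/\Gamma+V\log\Gamma$, with $U$
and $V$ holomorphic on $\C M_0\times\C M_0$. On $\Gamma=0$, the function $U$
agrees with the product $U_0$ of parallel transport and the square root $u_0$ of
the van Vleck determinant. Call $P$ {\it log-free\/} if $V=0$. We use three
standard facts~\cite{hadamard,gunther}. They are statements about Taylor series,
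so they hold in any signature.
\begin{itemize}
\item $P$ is log-free if and only if $PU_0=0$ on $\Gamma=0$.
\item $P$ is log-free if and only if its transpose $\Delta_{-A}+C$ is.
\item If $P$ is log-free, then $C=-\Scal/6$ and $d{*F}=0$.
\end{itemize}
Use the radial gauge centred at the pole. Along a geodesic with tangent $k$ it
is given by $A(J)=\int_0^sF(k,J)$ for Jacobi fields $J$ vanishing at the pole.
Averaging the conditions for $P$ and its transpose gives
\begin{equation}\label{even}
u_0^{-1}(\Delta-\Scal/6)u_0+\ip AA=0\quad\mbox{on }\Gamma=0.
\end{equation}

\begin{prop}
$P$ has harmonic hulls if and only if it is log-free.
\end{prop}
\begin{proof}
Suppose $V=0$. Let $Y\subset\tilde\Omega$ be compact and connected and meet
$\Omega$. The points $x\in M_0$ with $\Gamma(z,x)=0$ for some $z\in Y$ form a
compact subset of~$\Omega$. Enclose it in a smoothly bounded
$\Omega_1\Subset\Omega$. Green's representation of a solution as an integral
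over $\partial\Omega_1$ has a meromorphic kernel, so it is holomorphic near~$Y$.
By Green's identity it is independent of~$\Omega_1$. This gives the extension.

Conversely, take $\Omega$ to be the interior of $M_0$ with a point $x$ removed.
Continuing $G(\,\cdot\,,x)$ round the cone $\Gamma=0$ near $x$ adds $2\pi iV$.
\end{proof}
The poles of $G$ show that $\tilde\Omega$ is then maximal in $\C M_0$.

\section{Harmonic hull in the exceptional case}
\begin{prop}\label{exceptional}
A coupled conformal Laplacian on an open subset of
$\Sigma(\epsilon)\times\Sigma(-\epsilon/4)$ is log-free if and only if, locally,
$F=\pm\frac i4\vol_1$.
\end{prop}
\begin{proof}
After complexification the two cases differ by $g\mapsto-g$, so take
$\epsilon=1$. Then $C=-1/4$. Let $r_1,r_2$ be the distances from the pole in the
two factors. If $F=\pm\frac i4\vol_1$, then in radial gauge the first factor
contributes to $P$ the operator
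\[\partial_{r_1}^2+\cot r_1\,\partial_{r_1}-\tfrac1{16}\tan^2(r_1/2)-\tfrac14
=\chi^{-1}\circ\big(\partial_{r_1}^2+\tfrac12\cot(r_1/2)\,\partial_{r_1}\big)
\circ\chi\]
on radial functions, where $\chi=\sqrt{\cos(r_1/2)}$. The operator in
parentheses is the radial Laplacian of $\Sigma(1/4)$. The product
$\Sigma(1/4)\times\Sigma(-1/4)$ is conformally flat and scalar-flat. Its
fundamental solution therefore gives
\[G=\frac{\mathrm{const}}{\sqrt{\cos(r_1/2)}\,\big(\cosh(r_2/2)-\cos(r_1/2)\big)},\]
which is meromorphic near the pole.

Conversely, suppose $P$ is log-free. By (\ref{even}) and the case just treated,
$\ip AA=-\frac1{16}\tan^2(r_1/2)$ on the cone. To lowest order this prescribes
$\ip{F(k,\cdot)}{F(k,\cdot)}$ for null~$k$. That quantity is the product of the
quadratic forms that $F^+$ and $F^-$ define on the two spin spaces. Hence
$F^\pm$ is a multiple of $\vol_1\pm\vol_2$. As $F^\pm$ are closed,
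$F=i(b_1\vol_1+b_2\vol_2)$ with $b_1,b_2$ constant. Then
\[\ip AA=-b_1^2\tan^2(r_1/2)-4b_2^2\tanh^2(r_2/4),\]
and putting $r_2=ir_1$ gives $b_1^2=1/16$ and $b_2=0$.
\end{proof}

\section{Harmonic hull in the half conformally flat case}\label{half}
\subsection{A Bateman formula for the fundamental solution}
From now on $M$ is complexified. Locally its null geodesics form a contact
five-manifold~$\A$, and there is a double fibration
$\A\leftarrow\XX\rightarrow M$, where $\XX$ is the bundle of null
directions~\cite{lebrun}. The geodesics through $x$ form a Legendrian surface
$Q_x$, the {\it sky\/} of~$x$. It is the null quadric in ${\mathbf{P}}(T_xM)$,
and we call its generators $\alpha$-lines and $\beta$-lines.

A {\it chart\/} is a family $S(x,q)$, $q\in\C^2$, of functions on $M$ such that
$dS$ is null and $dS,dS_{q_1},dS_{q_2}$ are independent (cf.~\cite{FKN}). Then
$\xi=(q,S,S_q)$ are contact coordinates on $\A$, and $Q_x$ is the $1$-jet graph
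of $S(x,\cdot)$. Charts are obtained by prescribing $S$ to be affine in $q$ on a
null hypersurface. Their Taylor coefficients at a point of the hypersurface are
polynomial in~$q$. A generic such chart displays any finite set of Legendrian
germs as graphs.

Define $a(x,q)$ and $\theta(x,q)$ by
\[a^2\,{*dS}=dS\wedge dS_{q_1}\wedge dS_{q_2},\qquad\ip{dS}{d\theta+A}=0.\]
Since $d(a^2{*dS})=0$, the function $ae^\theta$ solves the transport equation.
Thus $P$ has formal solutions
$e^{-\lambda S}ae^\theta(1+b/\lambda+\cdots)$. We superpose them in the formal
integral
\begin{equation}\label{bateman}
\int e^{-\lambda\phi}\,a(x,q)\,a(y,q)\,e^{\theta(x,q)-\theta(y,q)}
(1+b/\lambda+\cdots)\,d^2q,\qquad\phi=S(x,q)-S(y,q).
\end{equation}
The points $x,y$ lie on a common null geodesic when $\phi=\phi_q=0$. Put
\[\Lambda=\phi_{qq},\qquad T=\phi_{qqq},\qquad D=\det\Lambda.\]
Stationary phase evaluates (\ref{bateman}) as
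$\lambda^{-1}e^{-\lambda\phi_c}c_0(1+(E+b)/\lambda+\cdots)$, where $\phi_c$ is
the critical value. Here $D^3E$ is a polynomial in the $q$-derivatives of $\phi$
and of the logarithm of the amplitude. Modulo $D$ it equals
\[R=D^3\big(\tfrac1{12}\Lambda^{il}\Lambda^{jm}\Lambda^{kn}
+\tfrac18\Lambda^{ij}\Lambda^{kl}\Lambda^{mn}\big)T_{ijk}T_{lmn},\]
where raised indices denote the inverse matrix. If $\Lambda$ has rank one and
kernel $v$, then $R$ is a non-zero multiple of $T(v,v,v)^2$.

\begin{lem}\label{identity}
On the cone of $y$ we have $PU_0/U_0=2\ip{dS}{d(E+b)}$. Thus $P$ is log-free if
and only if $E+b$ is constant as $x$ moves along the geodesic.
\end{lem}
\begin{proof}
The integral (\ref{bateman}) is a formal solution in~$x$. So $c_0$ solves the
transport equation for $\phi_c$, and $Pc_0/c_0=2\ip{d\phi_c}{d(E+b)}$. Let $s$
be the affine parameter from $y$ along $\mathrm{grad}\,S$. The $s$-derivative of
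$S_{q_iq_j}$ is $-\ip{dS_{q_i}}{dS_{q_j}}$, which has determinant $\pm a^4$.
Hence $c_0\sim\mathrm{const}/s$, while $d\Gamma=2s\,d\phi_c$ on the cone. It
follows that $c_0/\phi_c$ is a constant multiple of $U_0/\Gamma$, up to a term
regular along the cone. Apply $P$ to both and compare poles.
\end{proof}

\subsection{The Penrose--Ward case}
Along a null geodesic with tangent $k$, let $m_\pm$ be a parallel null frame of
$k^\perp/k$ with $\ip{m_+}{m_-}=1$, such that $k\wedge m_+$ is an
$\alpha$-plane. Put $\Psi_\pm=W(k,m_\pm,k,m_\pm)$. These are the values of the
quartic forms defined by $W^\pm$. With a suitable sign convention, the Jacobi
operator sends $m_\pm$ to $\Psi_\pm m_\mp$ modulo~$m_\pm$.

\begin{prop}\label{ward}
Suppose $W^+=0$. A coupled conformal Laplacian is log-free if and only if
$F^+=0$, or $W=0$ and $F^-=0$.
\end{prop}
\begin{proof}
Suppose $F^+=0$. Let $Z_1,Z_2,q_1$ be coordinates on the twistor space, and take
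$S=Z_1(x,q_1)+q_2Z_2(x,q_1)$. Then $a$ is independent of~$q_2$. We may take
$\theta$ independent of $q_2$ too, because $A$ is flat on the $\alpha$-surfaces.
Since $\phi$ is linear in $q_2$, stationary phase is exact and $E=0$. By
Lemma~\ref{identity}, $PU_0/U_0$ is independent of $y$ along the geodesic. It
vanishes at $y=x$ because $C=-\Scal/6$.

Conversely, suppose $P$ is log-free. By (\ref{even}) and the case $A=0$, we have
$\ip AA=0$ on the cone. To lowest order this says $F(k,m_+)F(k,m_-)=0$, so
$F^+=0$ or $F^-=0$. In the second case, evaluating $A$ on the Jacobi fields
$sm_++\cdots$ and $sm_--\frac16s^3\Psi_-m_++\cdots$ gives
\[\ip AA=\tfrac1{24}\Psi_-F(k,m_+)^2s^4+O(s^5).\]
So $F=0$ or $W=0$.
\end{proof}

\section{Generalities on conjugate points}\label{generalities}
In Sections \ref{generalities}--\ref{remaining} we suppose that $P$ is log-free
and that neither $W^+$ nor $W^-$ vanishes identically. Lemma~\ref{identity}
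suggests that $T(v,v,v)=0$ at conjugate points, since $E$ would otherwise have a
pole. We now construct conjugate points to which this reasoning applies.

\subsection{Jacobi varieties}
The contact hyperplane at $\gamma\in\A$ is the symplectic space of Jacobi fields
with values in $k^\perp/k$. Those vanishing at $\gamma(s)$ form the Lagrangian
plane $L_s$ tangent to the sky of $\gamma(s)$. We regard $L_s$ as a line in
$\C{\mathbf{P}}^3$, and also as a point of the Lagrangian Grassmannian, a
quadric in $\C{\mathbf{P}}^4$. The velocity $J$ of this Jacobi curve
(cf.~\cite{AZ}) is the metric of $k^\perp/k\cong L_s$.

The null vectors $v_\pm(s)$ of $J$ are tangent to the two generators of the sky.
They trace Legendrian curves $\Sigma_\pm\subset\C{\mathbf{P}}^3$. The curve
$\Sigma_\pm$ is planar only if it is a line, which happens when
$\Psi_\pm\equiv0$. Call $\gamma$ {\it ordinary\/} if $\Psi_+\Psi_-\not\equiv0$
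along it. Then no Lagrangian line meets all the $L_s$, because the point of
intersection would be one of the $v_\pm(s)$.

Let $\gamma$ be ordinary and let $X$ be the Zariski closure of its Jacobi curve.
The equation $D=0$ on $X\times X$ says that two lines meet. Consider a component
of this hypersurface other than the diagonal, and let $v$ span the intersection
of a generic pair of lines on it. Call the component {\it regular\/} if $D$
vanishes simply on it, and {\it null\/} otherwise. The derivatives of $D$ along
the two Jacobi curves are multiples of the two values of $J(v,v)$. When $X$ is a
curve, $v$ is therefore non-null at both ends in the regular case and null at
both ends in the other.

When $X$ is a curve we use $s,t$ for points of its normalisation. Let a generic
$s$ have $p$ regular conjugates, $k_+-1$ conjugates with $v=v_+(s)$, and
$k_--1$ with $v=v_-(s)$. The last two kinds are its $\alpha$-conjugates and
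$\beta$-conjugates. Let $N(t)$ be the matrix that sends the value at $\gamma(s)$
of a Jacobi field in $L_t$ to its derivative. It is rational in $t$, with poles
only at $s$ and its conjugates. Put $f=\ip{Nm_+}{m_+}$ and $h=\ip{Nm_+}{m_-}$.
The Jacobi equation gives the following, where $\tau$ is the affine distance to
$\gamma(s)$ from the nearby point of $\gamma$ whose line meets~$L_t$.
\begin{itemize}
\item At a regular conjugate, $N$ has a simple pole with residue a multiple of
$v\otimes v$.
\item At $s$ and at its $\alpha$-conjugates, $D$ has a double zero,
$h\sim1/\tau$, and $f\sim-\Psi_+\tau/3$.
\item At a $\beta$-conjugate, $D$ has a double zero, $h\sim1/\tau$, and $f$ has
a double pole.
\end{itemize}
A zero of $D$ of higher order would make $L_t$ tangent to $\Sigma_\pm$. For
generic $t$ this is excluded because $J$ is non-degenerate.

\begin{lem}\label{curves}
Let $\gamma$ be ordinary. If $\dim X\geq2$, there is a regular component. If $X$
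is a curve, the following hold, also with $k_+$ and $k_-$ interchanged.
\begin{enumerate}
\item If $k_-=1$, then $p\geq1$. If in addition $k_+>1$, then $k_+\leq p-1$.
\item If $p=0$, then $k_+=k_-\in\{2,3\}$.
\item If $p\leq1$, then $t\mapsto L_t$ is injective.
\item If $p=k_+=k_-=1$, then the direction $v$ of the regular conjugate is
parallel along~$\gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose $\dim X\geq2$ and all components are null. At a generic incident pair
$(L,L')$, every tangent vector to $X$ at $L$, regarded as a quadratic form,
vanishes on~$v$. So $X$ is a surface and $v$ is determined by $L$, and likewise
by~$L'$. Counting dimensions, $X$ consists of all Lagrangian lines through the
points of a curve. But each of these pencils contains a line meeting a given
$L$, and this gives a component on which $v(L)\neq v(L')$, a contradiction.

(1) The function $f$ is non-zero, with at least $k_+$ zeros and at most $p$
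poles. Suppose $p=k_+>1$. Then $\Sigma_+\neq\Sigma_-$. Now $fD$ vanishes exactly
when $L_t$ meets the tangent to $\Sigma_+$ at $v_+(s)$. So a generic $L_t$ meets
only the tangent at $v_+(t)$, with multiplicity three. But the tangent
developable of a non-planar curve has degree at least four.

(2) Suppose $k_+\geq k_-$ and put $\sigma=v_+(s)$. The plane curve
$t\mapsto L_t\cap\sigma^\perp$ has coordinates $[1:h:f]$. This parametrisation
is birational because the multiple curves $\Sigma_\pm$ of the ruled surface are
not planar. Its degree is $k_++2k_--2$. At $\sigma$ there are $k_+$ branches.
They osculate one another, since $hf\to-\Psi_+/3$ on each. On each of the $k_+$
rulings through $\sigma$ there is a point with $k_--1$ branches tangent to that
ruling. With $i=k_+$ and $l=k_--1$, the genus is at most
\[\binom{i+2l-1}2-3\binom i2-2i\binom l2=-(i-2)l^2+3(i-1)l-(i^2-1).\]
By (1) we have $0<l<i$. The right hand side is then zero for $(i,l)=(2,1)$ and
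$(3,2)$, and negative otherwise.

(3) If $p=0$, a double ruling would give a further singularity of the plane
curve in~(2). If $p=1$, regular conjugacy is an involution $\iota$, and
$\iota(s)$ is the only zero of odd order of $D(L_s,\cdot)$. So $L_s$
determines~$s$.

(4) For $e\perp v$, the function $\ip{Nv}e$ has no poles and so is constant.
Thus all the $L_t$ respect one splitting of the Jacobi fields into two
symplectic planes, and the Jacobi equation splits accordingly.
\end{proof}

\subsection{Companions}
We shall use formal germs over $\C$ and the following device, in the spirit
of~\cite{seidenberg}. Given countably many formal power series $f_i(u)$, embed
in $\C$ the countable field generated by them and their derivatives, by a map
$\iota$ say. Replace each $f_i$ by
\begin{equation}\label{taylor}
\sum_I\iota(\partial^If_i)\,u^I/I!.
\end{equation}
The new series satisfy the same algebraic differential equations over
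${\mathbf{Q}}$ as the old. In addition, any such equation that holds at the
origin now holds identically. We call this {\it passing to a generic point\/}.
If we first restrict all derivatives to a formal subvariety, we obtain a generic
point of that subvariety. Any two generic points differ by an automorphism
of~$\C$, acting on coefficients.

A {\it copy\/} is a generic point of the conformal manifold~$M$. An algebraic
statement proved for one copy holds for all. For a copy with origin $x$, let
$\C_x$ be the algebraic closure of the field generated by its Taylor
coefficients. An object at $x$ is {\it fixed\/} if it is defined over $\C_x$, and
{\it moving\/} otherwise. Automorphisms of $\C$ over $\C_x$ are transitive on the
generic points of any fixed irreducible variety.

Outside a countable union of proper analytic subsets, the germ of $M$ at a real
point is a copy. Complex conjugation therefore gives an involution $j$ that
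preserves everything canonically attached to a copy. Because $g$ is Riemannian,
\begin{equation}\label{reality}
\mbox{$j$ preserves each family of generators of $Q_x$ but fixes no generator.}
\end{equation}
We call $j$-invariant objects {\it real\/}.

Near a point of $\XX$, the conformal structure is determined by the Hessian
$H=S_{qq}$, regarded as a function of $\xi$ and a parameter $s$ along the
geodesics. After a linear change of $q$ we may take $s=H_{11}$. Let ${\mathbf{k}}$
be the field of fractions of $\C[[\xi]]$.

\begin{defn}
Suppose two formal conformal germs are given, with origins $x$ and $y$, together
with a contact isomorphism between the germs of their spaces of null geodesics
at geodesics through the origins. We denote both geodesics by~$\gamma$. The
germs are companions if their functions $H$ satisfy the same algebraic
differential equations over~${\mathbf{k}}$.
\end{defn}

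This is an equivalence relation, independent of the chart. For each finite list
of monomials in the derivatives of $H$, it says that the successive
$s$-derivatives of the list span the same ${\mathbf{k}}$-space for both germs.
So it is expressed by the vanishing of minors, and it survives passage to a
generic point. A generic point of any companion of $M$ is a copy. We name
companions by their origins, use $s$ and $t$ for their parameters, and define
$\phi,\Lambda,T,D,R$ for a pair of companions by the previous formulae.

\begin{lem}\label{exist}
For generic $\gamma$, the generic point of each component of $\{D=0\}$ in
$X\times X$ is the pair $(L_x,L_y)$ of two companions. If $X$ is a curve for
generic $\gamma$, this holds for every ordinary~$\gamma$.
\end{lem}
\begin{proof}
Restrict $H$ and all its derivatives to~$\gamma$. They lie in a countable field
closed under $\partial_s$, and $X$ is defined over its subfield of constants.
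The component dominates both factors. So its generic point extends to two
embeddings of this field in $\C$ that agree on the constants. Apply
(\ref{taylor}) to both. The resulting series satisfy every equation that $H$
does, with the same transported coefficients.

For generic $\gamma$ the construction is injective on the differential field of
$H$, so there are no further equations. If the generic $X$ is a curve, then $H$
is algebraic over ${\mathbf{k}}(s)$, and again there can be no further
equations.
\end{proof}
The same proof applies when $X$ is replaced by the closure of any longer list of
derivatives of~$H$.

\begin{lem}\label{nofold}
Suppose that $D$ does not vanish identically on $\gamma$, for a pair of
companions. Then $D$ divides $R$, and no factor of $D$ is independent of $s$ or
of~$t$.
\end{lem}
\begin{proof}
A factor independent of $t$ would dominate $\A$. It would give a line meeting
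all the $L_t$ on a generic geodesic, which is impossible. The same goes for~$s$.

Let ${\mathbf{K}}_0$ be the differential field generated over ${\mathbf{k}}$ by
$H$, and let ${\mathbf{K}}\supset{\mathbf{K}}_0$ contain $a$, $\theta$, $b$ as
well. Since ${\mathbf{k}}$ is the field of constants of $\partial_s$, the ring
${\mathbf{K}}\otimes_{\mathbf{k}}{\mathbf{K}}$ embeds in the functions of
$(\xi,s,t)$ and has no non-trivial $\partial_s$-stable ideal. A pole of $E$
would therefore survive differentiation. But $\partial_sE=-\partial_sb$ by
Lemma~\ref{identity}. Hence $E\in{\mathbf{K}}\otimes{\mathbf{K}}$, and $D$
divides $R$ in this ring. By faithful flatness it does so in
${\mathbf{K}}_0\otimes{\mathbf{K}}_0$.

This statement passes to any pair of companions. It says that $R/D$ has a
denominator $g_1(\xi,s)g_2(\xi,t)$. Such a denominator is coprime to~$D$.
\end{proof}

\subsection{Foci}
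For two companions $M,M'$, let $\cP=\XX\times_\A\XX'$. This is the
seven-dimensional manifold $\{\phi=\phi_q=0\}$. The covectors $(dS,-dS')$
annihilate the image of $T\cP$ in $T(M\times M')$, and the kernel of
$T\cP\to T(M\times M')$ is $\ker\Lambda$. A {\it circle\/} in a sky is a
non-singular plane section $e^\perp$. We identify it with the non-null point
$e\in{\mathbf{P}}(T_xM)$.

We call $y$ a {\it regular focus\/} of $x$ if $\Lambda$ has rank one at the
origin and its kernel $v$ is non-null for both germs.

\begin{lem}\label{regular}
Let $y$ be a regular focus of~$x$. The hypersurface $\cW=\{D=0\}$ projects onto
a five-manifold $Z\subset M\times M'$. This submerses onto $M'$ and $M$, with
kernels spanned by non-null vectors $e\in TM$ and $e'\in TM'$. The two metrics
are proportional on its conormal bundle, and the skies $Q_x,Q_y$ touch along the
circle $e^\perp\cong e'^\perp$.

The bracket $n=[e,e']$ is independent of $e$ and $e'$. The germs are companions
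at every point $k$ of the circle with $\ip nk\neq0$.
\end{lem}
\begin{proof}
The hypersurface $\cW$ is smooth and transverse to $\partial_s$ and
$\partial_t$. By Lemma~\ref{nofold}, $T(v,v,v)=0$ on $\cW$, so $v$ is tangent to
it. Hence $\cW\to M\times M'$ has constant rank five. A vector $(e,0)$ tangent
to $Z$ is orthogonal to $k$ and $v$, and $(k,0)$ is not tangent to~$Z$. So these
vectors form one non-null line, and the same holds on the other side. The
covectors along a fibre of $\cW\to Z$ form an arc on the null conics of both
metrics in the conormal space. The two conics therefore coincide.

Take coordinates $q=(v,w)$ in which the circle is $w=0$ and, along it,
$dS=m(v)k_0(v)$ with $k_0$ a quadratic polynomial. Then
$\phi=\frac12\mu(v)w^2+O(w^3)$. Up to constant factors,
$a^2=m\,\partial_w\ip e{dS}$ and $a'^2=m\,\partial_w\ip{e'}{dS'}$. Moving along
$e'$ displaces the circle by $\delta w=\partial_w\ip{e'}{dS'}/\mu$.
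Differentiating $\ip e{dS}=0$ along $e'$ now gives
\begin{equation}\label{bracket}
m^3\mu\,\ip n{k_0}=\mathrm{const}\cdot a^2a'^2,\qquad\mathrm{const}\neq0.
\end{equation}
In particular $n$ is independent of $e,e'$.

Extend $\cW$ to the whole bundle of conics over~$Z$. Its maps to $\XX$ and
$\XX'$ match the contact forms and are local isomorphisms where $\ip nk\neq0$.
So they define a contact isomorphism there. The minors that express
companionship are power series on $Z$ with coefficients rational on the circle.
If they vanish near one point of the circle, they vanish near all.
\end{proof}

The one or two points with $\ip nk=0$ are the {\it distinguished\/} points of
the circle. There $Q_y$ is still a smooth Legendrian surface in~$\A$. In a
generic chart it is given by the critical value of $S$ on the curve
$\{x:(x,y)\in Z\}$.

Next suppose that $D$ is a unit times the square of a function whose zero set
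$\cW$ is transverse to $\partial_s$ and $\partial_t$. This is so at a generic
point of a null component. Then we call $y$ a {\it null focus\/} of~$x$. It is an
$\alpha$-focus or a $\beta$-focus according as $\ker\Lambda$ is generically
$v_+$ or $v_-$ at~$x$.

\begin{lem}\label{null}
If $y$ is a null focus of $x$, the skies touch along a common generator, and the
germs are companions at all its points. On this line $\Lambda$ vanishes at
exactly one point, and it vanishes simply there.
\end{lem}
\begin{proof}
Take an $\alpha$-focus. The isomorphisms $\XX\cong\cW\cong\XX'$ match the
preimages of $v^\perp\subset T\A$. On $\XX$ this preimage is pulled back from
the tautological rank three distribution ${\mathcal{D}}$ on the five-manifold of
$\alpha$-planes, and its Cauchy characteristics are the $\alpha$-lines. So the
two five-manifolds and their distributions are identified. As $\XX$ is the
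projectivised annihilator of ${\mathcal{D}}$, the identification extends along
the whole line and preserves contact forms. Companionship extends as in
Lemma~\ref{regular}.

The directions of the geodesics in our line fill a line
$\ell\subset{\mathbf{P}}({\mathcal{D}})$, namely the twistor distribution
of~\cite{AN}. The fibres over $M$ and $M'$ give two distinct points of the
affine plane ${\mathbf{P}}({\mathcal{D}})\setminus\ell$. We have $L_x=L_y$
exactly where the line joining them crosses~$\ell$.
\end{proof}

\begin{coro}\label{touch}
Suppose two companions have $\Lambda$ of rank one at the origin and
$D\not\equiv0$ on~$\gamma$. Then their skies touch along a smooth curve, which
lies in a plane section of each. The skies also touch along a smooth curve if
the first germ is a regular focus of a companion, taken at a distinguished
point, provided that $D\not\equiv0$ as the second point moves along~$\gamma$.
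\end{coro}
\begin{proof}
By Lemma~\ref{nofold}, a generic point of any component of $\{D=0\}$ is a
regular or null focus. The curve of contact there is $\phi_w=0$, where $w$ is
transverse to $\ker\Lambda$. This curve stays smooth on specialising to the
origin.
\end{proof}
If $v$ has weight one and $w$ has weight two, we then have
\begin{equation}\label{square}
\phi=\tfrac12\mu(w-\rho v^2)^2+\mbox{terms of higher weight}.
\end{equation}
If three such leading terms sum to zero and all three $\mu$ are non-zero, then
the three $\rho$ are equal.

\begin{lem}\label{monopole}
Three companions, at a generic point, cannot be regular foci of one another
along one circle with the same two distinct distinguished points.
\end{lem}
\begin{proof}
Extend the three embeddings of ${\mathbf{K}}_0$ so as to include the amplitudes.
Then $E$ has no poles for any ordered pair. Move $x$ a distance $s$ along the
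geodesic $v=v_0$. On the circle this adds $\mathrm{const}\cdot s\,m(v-v_0)^2$
to~$\phi$, to first order. Rescale $w$ by $\sqrt s$ and integrate it out. The
coefficient of $1/s$ in $E$ is then a non-zero multiple of the second derivative
at $v_0$ of
\[aa'e^{\theta-\theta'}\mu^{-1/2}m^{-3/2}.\]
So this function is linear in~$v$. By (\ref{bracket}) it is a constant times
$\ip n{k_0}^{1/2}e^{\theta-\theta'}$. The same holds with $x$ and $y$
interchanged. Writing $\ip n{k_0}=\ell_1\ell_2$ with $\ell_1,\ell_2$ linear, we
get $e^{2(\theta-\theta')}=\mathrm{const}\cdot(\ell_1/\ell_2)^{\pm1}$. The
product of three such functions cannot be constant.
\end{proof}

\section{Circles in a sky}\label{circles}
For a copy $x$, let $\cB\subset{\mathbf{P}}(T_xM)$ be the Zariski closure of the
set of circles of its regular foci. The circle of a focus is determined by the
second and third derivatives of $S$ and $S'$. So Lemma~\ref{exist} shows that
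each generic point of each component of $\cB$ is the circle of a focus. The
bracket $n$ is tangent to $\cB$, so every component has positive dimension. The
variety $\cB$ is real and may be empty.

A line of circles is a {\it pencil\/}. Its members pass through two {\it base
points\/}, possibly coincident. If it is a component of $\cB$, these are the
distinguished points. This section proves the following.

\begin{prop}\label{pencils}
For generic $\gamma$, the variety $X$ is a curve, and $\cB$ is a union of
$p\leq2$ real pencils. If $p=2$, they are polar lines.
\end{prop}

\subsection{Nodes}
Two companions $y,y'$ form a {\it node\/} if $\Lambda$ vanishes on a
five-manifold $\cN\subset\cP$ and $T$ is neither zero nor a cube there. We take
a generic point of~$\cN$. The zero of $\Lambda$ in Lemma~\ref{null} is a node.

\begin{lem}\label{node}
At a node there are linear coordinates $z,\bar z$ on $L_y=L_{y'}$ in which, up
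to scale,
\[T=z^2(\bar z+cz),\qquad J_y=z\bar z,\qquad J_{y'}=z(\bar z+\kappa z).\]
The manifold $\cN$ maps isomorphically onto a hypersurface in the space $\XX$ of
either germ. It meets $Q_y$ in a curve with tangent $(1,2\kappa-3c)$, and
$Q_{y'}$ in a curve with tangent $(1,-3c)$. It is invariant under the geodesic
flow if and only if $\kappa=0$.
\end{lem}
Here $\bar z$ is simply a second coordinate.
\begin{proof}
The image of $d\Lambda$ has dimension at most two. It contains $J_y$, $J_{y'}$
and the polars $T(u,\cdot,\cdot)$, so it is the plane of polars. Take lowest
order terms in Lemma~\ref{nofold}. They show that $T$ vanishes on the kernel of
each of its singular polars. This fails for a sum of two independent cubes. So
$T$ has a double factor $z$, which then divides every polar. The remaining
statements follow by solving
\[T(\delta q,\cdot,\cdot)+\delta s\,J_y-\delta t\,J_{y'}=0.\qedhere\]
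\end{proof}

Let $B\subset Q_y$ be the smallest fixed subvariety containing~$\gamma$, and
define $B'\subset Q_{y'}$ likewise. They contain the curves in the lemma. Name
the generators of $Q_y$ so that the $\alpha$-line is tangent to $z=0$. Then $B$
is not an $\alpha$-line.

\begin{lem}\label{third}
At a node, let $x$ be a regular focus of $y$ whose circle passes through
$\gamma$ in the direction~$u$. Then $T(u,u,u)=0$, and $Q_x$ touches $Q_y$ and
$Q_{y'}$ along curves with different $\rho$ in~(\ref{square}).

There is no companion $x$ such that $L_x\cap L_y$ is the $\beta$-direction, this
direction is null for $x$, and $D\not\equiv0$ as $x$ moves along~$\gamma$.
\end{lem}
\begin{proof}
Corollary~\ref{touch} applies to $(x,y')$. In the first case this is clear if
$u$ is non-null for~$y'$. Otherwise $\kappa\neq0$, so $\gamma$ is generic and
hence ordinary. Subtracting the two expansions (\ref{square}) gives
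$T(u,u,u)=0$, and shows that the two $\rho$ agree only if $u$ is the double root
of~$T$. In the second case both curves lie in plane sections of $Q_x$ tangent to
a generator. So both are that generator, although $u$ is not the double root.
\end{proof}

\subsection{Tangencies}
A {\it tangency\/} is a pair of regular foci $y,y'$ of $x$ whose circles are
distinct and tangent at a point $\gamma$ that is distinguished for neither.

\begin{lem}\label{tangency}
At a tangency, $L_y=L_{y'}$, and a generic point of the locus of tangencies is a
node. At this node, $B$ and $B'$ are not both generators. The circle of $x$ is
the only circle of a focus of $y$ through $\gamma$, and it is not tangent to the
curve of Lemma~\ref{node}.
\end{lem}
\begin{proof}
Tangency is one equation on $Z\times_MZ'$. Its derivatives along the two fibres
are non-zero multiples of $\ip nk$ and $\ip{n'}k$. So it defines a five-manifold
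$\cN$, isomorphic to both $Z$ and $Z'$. If $L_y\neq L_{y'}$ at a generic point,
then all three pairs have the form~(\ref{square}). The circles would osculate,
and hence coincide. So $\Lambda=0$ on $\cN$, and the common tangent $v$ is a
simple root of~$T$. Thus we have a node, with $v=(1,-c)$.

As $v$ is non-null for $y$ and $y'$, we have $c\neq0$ and $c\neq\kappa$. The
second inequality says that $v\neq(1,2\kappa-3c)$. If $B$ and $B'$ were both
generators, then $2\kappa=3c=\kappa$, contrary to the first.

Let $\tilde x$ be another regular focus of $y$ whose circle passes
through~$\gamma$. By Lemma~\ref{third} it has direction~$v$. Computing
$S_y-S_{y'}$ through $x$ and through $\tilde x$ gives
\[\mu\big((w-\rho_1v^2)^2-(w-\rho_2v^2)^2\big)
=\tilde\mu\big((w-\tilde\rho_1v^2)^2-(w-\tilde\rho_2v^2)^2\big)\neq0.\]
If $\mu=\tilde\mu$, this gives $\rho_1=\tilde\rho_1$. If not,
Corollary~\ref{touch} applies to $(\tilde x,x)$, and the remark after
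(\ref{square}) gives the same conclusion. So the two circles in $Q_y$ coincide.
\end{proof}

\begin{lem}\label{lines}
Every component of $\cB$ is a pencil.
\end{lem}
\begin{proof}
Suppose first that there is a tangency, and that $B$ is not a generator. The
planes $k^\perp$, for $k\in B$, have at most one common point. A generic one
meets any component other than a line in at least two moving points, counted
with multiplicity. On a curve, a multiple point is a circle tangent to~$B$. This
contradicts Lemma~\ref{tangency}.

Now suppose there is no tangency. A generic tangent line to the quadric then
meets $\cB$ at most once. So the components of dimension at least two amount to
a single real plane $e_0^\perp$, if there are any. Its generic circle meets the
circle $e_0$ in two points, and these are not both distinguished because
$n\perp e_0$. Two generic circles through the same undistinguished point of
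$e_0$ give a tangency. So all components are curves.

Let $Y$ be a component of degree $d>1$, and let $e\in Y$ be generic. Its
distinguished points are its points of contact with the envelope of the family,
or else are fixed points common to all its members. The circles tangent to $e$
are the zeros of
\[\delta(e')=\ip e{e'}^2-\ip ee\ip{e'}{e'}.\]
Every zero $e'\neq e$ on $\cB$ touches $e$ at a point distinguished for~$e$.
Indeed, if the point of contact is distinguished for $e'$, or if $e'$ is fixed,
then all members of $Y$ touch a fixed curve or pass through a fixed point there.
There are three cases.

If $n$ is null, the members of $Y$ osculate their envelope and $Y$ is not
planar. Then $\delta$ has a zero of order four at $e$ and no other zero on~$Y$.
This is impossible since $d\geq3$.

In the other two cases $n$ is non-null. Let $k$ be a moving distinguished point.
At any $e'\neq e$ that touches $e$ at $k$, the functions $\delta$ and $\ip k{e'}$
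vanish to the same order on each branch of~$\cB$. To see this, write the
envelope as $w=0$ and the circle $e$ as $w=\rho v^2+\cdots$ with $\rho\neq0$.
The circles on the branch are $w=g(v,\tau)$. Here $g=(v-\tau)^l\cdot$unit if
$e'$ is moving, and $g=\tau^l\cdot$unit if it is fixed. In both cases the
critical value of $\rho v^2+\cdots-g$ has the same order as $g(0,\tau)$.

If both distinguished points move, then $\delta$ and the two functions
$\ip k{e'}$ each vanish doubly at~$e$. Counting the other zeros on $Y$ gives
$2d-2\leq2(d-2)$, which is absurd.

If one of them is a fixed point $k_1$, count zeros on $jY$. This curve lies in
$(jk_1)^\perp$ but not in $k_1^\perp$, and it does not contain~$k_1$. So none of
its members touches $e$ at $k_1$, and we get $2d\leq d$.
\end{proof}

\begin{lem}\label{pairs}
Two distinct pencils in $\cB$ have a tangency unless they share a base point or
are polar. In particular, a pencil $\Pi$ that is not real has a tangency
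with~$j\Pi$.
\end{lem}
\begin{proof}
Suppose that $\Pi,\Pi'$ have no common base point. For generic $e\in\Pi$, the
function $\delta$ has two distinct zeros on~$\Pi'$. A moving zero gives a
tangency. A fixed zero is a base point of $\Pi$ or, if the base points coincide,
a member of~$\Pi$. So two fixed zeros make $\Pi'$ the polar of~$\Pi$.

If $\Pi$ and $j\Pi$ share a base point $k$, they also share $jk$ and are equal.
They cannot be polar, since $k$ and $jk$ would then lie on one generator,
contrary to~(\ref{reality}).
\end{proof}

\begin{lem}\label{single}
For generic $\gamma$, the variety $X$ is a curve, and $p$ is the number of
pencils in~$\cB$.
\end{lem}
\begin{proof}
By Lemma~\ref{curves} it suffices to show that two foci $y_1,y_2$ with the same
generic circle of $\Pi$ have $L_{y_1}=L_{y_2}$. If not, they are regular foci of
each other. If $\Pi$ is real, its base points are distinct. They are the
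distinguished points of all three pairs, because the circle lies on only one
pencil at~$y_1$. This contradicts Lemma~\ref{monopole}. If $\Pi$ is not real,
the circle has a tangency with some $y'$. At the point of contact
$L_{y_1}=L_{y'}=L_{y_2}$, contradicting (\ref{bracket}) for $(y_1,y_2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pencils}]
By Lemmas \ref{lines}--\ref{single} it suffices to show that there is no
tangency. Suppose there is one. Then $p\geq2$, so the varieties $B,B'$ of its
node are curves.

We claim that every node arising from a tangency is the node of a null focus. On
$\{D=0\}$ we have
$\Lambda_{z\bar z}^2=\Lambda_{zz}\Lambda_{\bar z\bar z}$. Near the node,
$\Lambda_{\bar z\bar z}$ is small compared with the other two entries. So
$\ker\Lambda$ tends to the $\alpha$-direction along any arc in $\{D=0\}$
approaching the node. On a regular component it is tangent to a member of a
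pencil in~$\cB$. Such tangents cannot tend to the $\alpha$-direction, because
the $\alpha$-line through $\gamma$ is moving and contains no base point. So the
component is null. Since $D$ has order two in $s$ and in $t$, the claim follows.

Choose the side of our tangency on which $B$ is not a generator. We claim that
$y$ has no $\beta$-focus. Otherwise there is one, $\tilde x$ say, along the
moving $\beta$-line through~$\gamma$. By Lemma~\ref{third}, $\gamma$ is its
node. By the same lemma applied to $x$, the cubic of this node is a multiple of
$\bar z^2(\bar z+cz)$. Thus $(\tilde x,y')$ is a node whose cubic is
$(\bar z+cz)(c_1z^2+c_2\bar z^2)$ with $c_1c_2\neq0$. Its only possible double
root is $v$, which is non-null for~$y'$. This contradicts Lemma~\ref{node}.

Call a pencil at $y$ {\it marked\/} if it supplies the only moving circle through
the generic point of the curve $B$ of some tangency. Different marked pencils
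have different curves~$B$. Each curve meets a generic $\alpha$-line at the node
of an $\alpha$-focus, and each $\alpha$-focus has only one node. If $p-1$
pencils are marked, then $k_+\geq p$, contradicting Lemma~\ref{curves}(1).

A pencil at $y$ is marked if the circle of its focus $x$ has a tangency
in~$Q_x$. So we are done unless some pencil $\Pi_0$ has no tangency. It is then
real, with base points $k,jk$. Every other pencil is polar to it or has $k$ or
$jk$ as a base point. As there is a tangency, some $\Pi\neq\Pi_0$ has base
points $k,k'$. This $\Pi$ shares no base point with the polar of $\Pi_0$, since
a pencil cannot have two distinct base points on one generator. Hence $\Pi_0$ is
the only pencil without a tangency.

Moreover $\Pi_0$ is not marked. If neither $\Pi$ nor $j\Pi$ has a moving circle
through the generic point of $B$, then $B$ is a common member or a generator
through a base point of each. Since $k'$ and $jk'$ lie on no common generator,
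$B$ is a member of $\Pi_0$ or a generator through $k$ or $jk$. In either case
$\Pi_0$ has no moving circle there. Thus a regular pair whose circle lies in
$\Pi_0$ at one end has its circle in $\Pi_0$ at the other end too. All the other
$p-1$ pencils are therefore marked.
\end{proof}

\section{Harmonic hull in the remaining cases}\label{remaining}
\subsection{The foliation of a pencil}
Let $\Pi\subset\cB$ be a pencil. It is a non-degenerate two-plane in $T_xM$,
and $y$ will denote its regular focus.

\begin{lem}\label{foliation}
The planes $\Pi$ are tangent to a foliation, and $g$ may be rescaled to make the
quotient map a Riemannian submersion. Let $\Theta$ be the vertical part of the
bracket of an orthonormal horizontal frame.
\begin{enumerate}
\item Write a null vector as $k=k_{\rm h}+k_{\rm v}$. Let $e\perp k$ be vertical
and $v\perp k$ horizontal. The direction $v$ of the pencil rotates along the
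geodesic at a rate proportional to
\[\ip{\mathrm{II}(k_{\rm v},e)}v+\tfrac12\ip{[k_{\rm h},v]}e,\]
where $\mathrm{II}$ is the second fundamental form of the leaves.
\item If the leaves are umbilic in $M$ and $M'$, horizontal transport between
them is by homotheties. If also $\Theta=0$, then $M$ and $M'$ are conformally
products with the same first factor, and $Z$ is the product of its diagonal with
a correspondence between the second factors.
\end{enumerate}
\end{lem}
\begin{proof}
The circle moves in a pencil at both ends. So the span of $e,e',n$ on $Z$ is
invariant under $e$ and $e'$, and hence is integrable. It projects to foliations
of $M$ and $M'$ with a common two-dimensional quotient. On the conormal bundle
of the leaves the two conformal structures agree. They are thus invariant under
$e$ and $e'$, and descend to the quotient. Choose a metric there and rescale $g$
and $g'$ accordingly. Statement (1) is the usual formula for $\ip{\nabla_ke}v$
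in a Riemannian submersion, up to the signs of its terms.

The conormal bundle of $Z$ is generically the graph of a canonical
transformation $T^*M\to T^*M'$. It preserves the metric Hamiltonians and all
functions on the quotient. Taking Poisson brackets, it preserves the horizontal
momenta $p_1,p_2$, and so also the Hamiltonian $h_0$ of the leaves. For umbilic
leaves, $\{p_i,h_0\}/h_0$ is a function on $M$ and also on~$M'$. It is therefore
constant along $e$ and $e'$, and hence on the leaves. This gives~(2).
\end{proof}

\subsection{Absence of null foci}
\begin{lem}\label{nonull}
If $p\leq1$, there are no null foci. In particular $p\neq0$.
\end{lem}
\begin{proof}
Suppose there are null foci. By Lemma~\ref{curves}, both kinds occur.

{\it Step 1: the curves $B$ are generators.} Consider the node of an
$\alpha$-focus. By Lemma~\ref{curves}(3) its geodesic $\gamma$ is not generic,
so $\kappa=0$ and $B$ is invariant under the geodesic flow. Suppose $B$ is not a
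generator. Then $\gamma$ is ordinary, and by Lemma~\ref{curves}(1) its curve $X$
has a regular conjugate or a $\beta$-conjugate. Realise this as a companion by
Lemma~\ref{exist}. By Lemma~\ref{third}, the first would give a tangency and the
second is impossible. So $B$ is a $\beta$-line and $c=0$.

Invariance under the flow means that the corresponding $\beta$-planes are
integrable, so $\Psi_-=0$ on~$B$. If $p=1$, then $B$ contains a base point of
$\Pi$. Otherwise a moving circle would pass through $\gamma$, whereas both roots
of $T=z^2\bar z$ are null. The same statements hold for $\beta$-foci.

{\it Step 2: a third curve.} A copy $x$ and its $\alpha$-foci along a generic
$\alpha$-line are null foci of one another. By the proof of Lemma~\ref{null}
they form $k_+$ points of an affine plane, and the node of a pair is the
direction of the line joining it. By (\ref{reality}), each point sees the others
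in at least two directions. If $p=0$, then $k_+\leq3$. If $p=1$, each point sees
exactly two directions, so no three are collinear. In both cases we have a
triangle $x,y_1,y_2$.

As the $\alpha$-line varies, the node of $(y_1,y_2)$ traces an irreducible real
curve $B_3\subset Q_x$. It is invariant under the flow, and by (\ref{reality})
it is not a generator. So a generic $\gamma\in B_3$ is ordinary for~$x$, though
it is not ordinary for $y_1$ or $y_2$.

The curve $X$ of this $\gamma$ has no $\alpha$-conjugate. Such a conjugate would
give a companion, and a generic point of $\{D=0\}$ would then be a focus of~$x$.
It could not be $y_1$ or $y_2$, whose Jacobi curves along $\gamma$ are not
ordinary. Nor could it be regular, since the circle of $\Pi$ through $\gamma$ is
non-singular. Regular conjugates persist under perturbation of $\gamma$, so $X$
has at most $p$ of them. Lemma~\ref{curves}(1) now shows that $p=1$ and that $X$
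has one regular conjugate and no null ones. By Lemma~\ref{curves}(4), the
direction of the pencil is parallel along the geodesics of~$B_3$.

{\it Step 3: a conformal Killing field.} By Step 1 and (\ref{reality}), all four
generators through the base points are invariant under the flow. So the two
horizontal null congruences are shear-free, which says that the leaves are
umbilic. If $\Theta=0$, then $M$ is conformally a product. Its Jacobi equation
then splits, and there are no null foci. So $\Theta\neq0$, and
Lemma~\ref{foliation}(1) identifies $B_3$ as the circle on which $k_{\rm v}$ is
parallel to~$\Theta$.

The invariance of this circle says that the orbits of $\Theta$ are geodesics of
the leaves and are preserved by horizontal transport. Since $\Theta$ is an
infinitesimal homothety of each leaf, its covariant derivative there is a
constant multiple of the identity. Rotating $\Theta$ through a right angle thus
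gives a Killing field of the leaf that commutes with~$\Theta$. Its constant
multiples form a line bundle over the quotient, on which horizontal transport is
flat. A parallel section is a conformal Killing field $K$ of $M$ with
$B_3=K^\perp$.

The Hamiltonian $\ip Kk$ is defined on~$\A$. The assertion that it comes from a
conformal Killing field orthogonal to $B_3$ is a system of algebraic
differential equations for $H$ over~${\mathbf{k}}$. So it also holds for the
companion~$y_1$. On our generic $\alpha$-line, the linear function $\ip Kk$
therefore vanishes at the node of $(y_1,y_2)$ and at the node of $(x,y_2)$. It
must then vanish identically, which is absurd.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
By Sections \ref{log}--\ref{half}, it remains to identify the conformal
structure when $P$ is log-free and $W^\pm\not\equiv0$.

If $p=1$, Lemmas \ref{nonull} and \ref{curves}(4) show that the rate in
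Lemma~\ref{foliation}(1) vanishes for every~$k$. Reversing $k_{\rm h}$ and $v$
separates its two terms. So the leaves are umbilic and $\Theta=0$. If $p=2$, the
leaves of each foliation are horizontal for the other submersion, and the same
conclusion holds. In either case $M$ is conformally a product of two surfaces.
Let their curvatures be $K_1$ and $K_2$, and let $\Pi$ be tangent to the second
factor.

Along a null geodesic $(\gamma_1,\gamma_2)$ with $\gamma_1$ of unit speed, the
Jacobi operator is $\mathrm{diag}(K_1,-K_2)$. Hence
$N=\mathrm{diag}(N_1,N_2)$. We apply the residue theorem to $N_1\,dN_2$ on~$X$.
The residue at $t=s$ is $(K_1+K_2)/3$.

At the focus $y$ of $\Pi$, only $N_1$ has a pole. The canonical transformation
of Lemma~\ref{foliation} matches the affine parameters at the two ends. So the
residue is, up to sign, the inverse square of the Wronskian of the normalised
Jacobi fields of the second factors that vanish at $x$ and~$y$. Call it $a_2$.
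By Lemma~\ref{foliation}(2) it is independent of~$\gamma_1$. Similarly, the
focus of the other pencil contributes a residue $a_1$ independent of~$\gamma_2$.
If $p=1$ we put $a_1=0$. Thus
\[(K_1+3a_1)+(K_2+3a_2)=0,\]
and both summands are constant.

It follows that $a_2$ is a function of $x$ alone. By the same argument on $M'$,
it is a function of $y$ alone. So it is constant along $e$, $e'$ and their
bracket, and $K_2$ is constant. Likewise $K_1$ is constant.

In suitable projective coordinates, the two components of the Jacobi curve are
now $\exp(2i\sqrt{K_1}\,s)$ and $\exp(2i\sqrt{-K_2}\,s)$, with $s$ in place of
the exponential for a flat factor. As $X$ is a curve and $M$ is not flat, the
two frequencies are in the ratio of coprime positive integers $l_1,l_2$. The
numbers of conjugates in the two directions are $l_1-1$ and $l_2-1$. By
Lemma~\ref{single} each is at most one, and they are not both zero. Hence
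$\{l_1,l_2\}=\{1,2\}$ and, after interchanging the factors if necessary,
$K_1=-4K_2\neq0$.

This conclusion is a system of identities for the curvature of the metric
$|W|g$. It holds at a generic point, and hence wherever $W\neq0$. Up to a
constant factor, that metric is therefore locally
$\Sigma(\epsilon)\times\Sigma(-\epsilon/4)$. Proposition~\ref{exceptional}
determines~$F$, up to a reflection of the first factor.\qed

\section{Huygens' principle in Lorentzian signature}\label{lorentz}
Take the exceptional operator with $\epsilon=-1$. In half-plane coordinates
$(x,r)$ on $\Sigma(-1)$ we may choose $A=i\,dx/4r$, so that
\[P=r^2\Big(\partial_r^2+\Big(\partial_x+\frac i{4r}\Big)^2\Big)
+\frac14\Delta_{S^2}+\frac14.\]
On the real slice $x=-it$ of the complexification this becomes
\[r^2\Big(\partial_r^2-\Big(\partial_t+\frac1{4r}\Big)^2\Big)
+\frac14\Delta_{S^2}+\frac14.\]
The coefficients are now real, and $Pu=0$ is equation~(\ref{new}). The vanishing
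of $V$, proved in Proposition~\ref{exceptional}, is a holomorphic identity and
so holds on this slice. By Hadamard's criterion~\cite{hadamard,gunther}, the
equation satisfies Huygens' principle in every causal domain.

Its metric is conformal to the product of a Lorentzian surface of curvature $-1$
and a sphere of curvature $1/4$. These curvatures do not sum to zero, so the
Weyl tensor is everywhere of type~D. The Weyl tensor of a plane wave is of
type~N or zero. This proves Theorem~\ref{wave}.

\end{document}
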